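\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}\newcommand{\F}{\mathbb F}\newcommand{\un}{\mathbf 1}
\newcommand{\Hh}{\mathcal H}\newcommand{\Aa}{\mathcal A}\newcommand{\Cc}{\mathcal C}
\newcommand{\Ee}{\mathcal E}\newcommand{\Mm}{\mathcal M}\newcommand{\Tt}{\mathcal T}
\newcommand{\Ll}{\mathcal L}\newcommand{\fa}{\mathfrak a}\newcommand{\ft}{\mathfrak t}
\newcommand{\bs}{\backslash}\newcommand{\mon}{\mathrm{mon}}\newcommand{\pt}{\mathrm{pt}}
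\newcommand{\ku}{\mathrm{ku}}\newcommand{\KU}{\mathrm{KU}}\newcommand{\RG}{\mathrm R\Gamma}
\DeclareMathOperator{\Map}{Map}\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sh}{Sh}\DeclareMathOperator{\Mod}{Mod}\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\Ss}{SS}\DeclareMathOperator{\Spr}{Spr}\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\DK}{DK}

\begin{document}

\title{Koszul Duality with Coefficients in Topological $K$-theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Hecke category of a complex reductive group in equivariant topological $K$-theory is monoidally equivalent to the monodromic Hecke category of the dual group with coefficients in the $K$-theory spectrum, away from the torsion primes of the dual group. It follows that Langlands dual flag varieties have equivalent categories of Bruhat-constructible sheaves of $\KU$-modules. No prime has to be inverted in types $A$, $B$ and $C$, although we show that the corresponding statement for ordinary cohomology is false modulo $2$ in type $C_3$. The proof rests on a rigidity theorem for Hecke categories over even ring spectra.
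\end{abstract}
\maketitle

\section{Introduction}
Fix a connected complex reductive group $G$ with simply connected derived subgroup, a Borel subgroup $B$ and a maximal torus $T\subset B$. Write $\check G\supset\check B\supset\check T$ for the Langlands dual groups. For a commutative ring spectrum $A$ under the algebraic $K$-theory spectrum $K(\C)$, we consider two monoidal categories. The \emph{$K$-motivic Hecke category} $\Hh^K_G(A)$ consists of $K$-motives on $B\bs G/B$ with coefficients in $A$. The \emph{monodromic Hecke category} $\Hh^\mon_{\check G}(A)$ consists of sheaves of $A$-modules on $\check G$ that are locally constant on Bruhat cells.

Eberhardt and Eteve \cite{EE1,EE2} study the case $A=\Z$, in which the higher $K$-groups are discarded, and prove that the two categories are then equivalent. Their method uses a weight structure with discrete heart, and for this reason topological $K$-theory is set aside in \cite[\S1.1]{EE2}. Our main result is that the duality holds for topological $K$-theory itself.

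\begin{theorem*}[Theorem \ref{thm:main}]
Let $t$ be the product of the primes $p$ for which $H^*(B\check G,\Z)$ has $p$-torsion. There is a monoidal $\ku[1/t]$-linear equivalence
\[\Hh^K_G(\ku[1/t])\simeq\Hh^\mon_{\check G}(\ku[1/t])\]
which preserves standard and costandard objects.
\end{theorem*}

For example, $t=1$ for $G=\GL_n$ and for $G=\mathrm{GSpin}_{2n+1}$. The spectrum $\ku$ is not a $\Z$-algebra at any prime, so the theorem is not obtained by extending scalars from the case $A=\Z$. It shows in particular that the left hand side, which is built from equivariant vector bundles, is the base change of a monoidal category defined over the sphere spectrum.

\subsection{Self-duality}
The equivalence for $A=\Z$ is asymmetric: it relates $K$-theory for $G$ to ordinary cohomology for $\check G$. With coefficients in $\KU$ the asymmetry disappears. Write $\Sh_{(B)}$ for the category of sheaves that are constant along Schubert cells.

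\begin{theorem*}[Theorem \ref{thm:selfdual}]
There is an equivalence
\[\Sh_{(B)}(G/B,\KU[1/t])\simeq\Sh_{(\check B)}(\check B\bs\check G,\KU[1/t])\]
which preserves standard and costandard objects and takes pushforwards from Bott--Samelson varieties to tilting objects.
\end{theorem*}

This statement depends only on the flag varieties and is symmetric in them. One may therefore choose the central torus freely and exchange $G$ with $\check G$. It thus holds with $t=1$ in types $A,B,C$, with $t=2$ in types $D,G_2$, with $t=6$ in types $F_4,E_6,E_7$ and with $t=30$ in type $E_8$. As an application, Langlands dual open Richardson varieties have the same topological $K$-theory away from $t$, see Corollary \ref{cor:richardson}.

\subsection{Ordinary cohomology}
In good characteristic, Achar and Riche \cite{AR} prove that the multiplicities of tilting perverse sheaves on $\check B\bs\check G$ are the stalk dimensions of parity sheaves on $G/B$. We show that this can fail in bad characteristic.

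\begin{theorem*}[see Theorem \ref{thm:failure}]
For $G=\mathrm{Sp}_6$, the multiplicities of tilting perverse $\F_2$-sheaves on $\check B\bs\check G$ differ from the stalk dimensions of parity sheaves on $G/B$. Self-duality is false for this group when $\KU$ is replaced by $2$-periodic cohomology with coefficients in $\F_2$.
\end{theorem*}

So for the pair $B_3,C_3$, Koszul duality holds integrally in $K$-theory and fails in ordinary cohomology.

\subsection{Rigidity}
We obtain the main equivalence by showing that the Hecke category has only one lift to $\ku[1/t]$. The obstructions to comparing two lifts lie in the odd self-extensions of the unit object of the Drinfeld center. The geometric core of the article is the following computation, which is valid with integral coefficients.

\begin{theorem*}[see Theorem \ref{thm:center}]
Let $\Lambda\subset\Q$ be a subring. There is a spectral sequence
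\[H^*\Big(B\check G,\ \bigoplus_{\lambda}H^*(\check G/\check P_\lambda,\Lambda)\Big)\Longrightarrow\Ext^*_{Z(\Hh^\mon_{\check G}(\Lambda))}(\un,\un),\]
where $\lambda$ runs over the dominant cocharacters of $\check T$.
\end{theorem*}

The flag varieties $\check G/\check P_\lambda$ appear as the components of a space of logarithms of $1\in\check G$.

\subsection{Earlier work}
Koszul duality for flag varieties is due to Beilinson--Ginzburg--Soergel \cite{BGS}, and its monoidal form to Bezrukavnikov--Yun \cite{BY}. Modular versions are proved in \cite{AR,AMRW}. The version for reduced $K$-motives was developed in \cite{Eb,Ta,EE1}, and we use it as an input. Devalapurkar \cite{De} studies the Satake category with coefficients in ring spectra and describes a degeneration of it. We know of no earlier duality for the Hecke category of a non-abelian group that holds over $\ku$ or $\KU$ itself.

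In characteristic zero, the center of the Hecke category is identified with character sheaves in \cite{BN,BFO}. Lemma \ref{lem:MV} adapts an argument of Mirkovi\'c--Vilonen \cite{MV}. The space of logarithms is modelled on the uniformization of Li--Nadler \cite{LN}, see also \cite{LNY}. Lemma \ref{lem:descent} is a descendability statement in the sense of Mathew \cite{Ma}.

\subsection{Further directions}
We do not prove the duality at torsion primes or for Kac--Moody groups, and our equivalence depends on choices. It would be interesting to construct it by a $T$-duality kernel, and to compare it with the conjectural duality for potent categorical representations \cite{BN2}.

\subsection{Notations and conventions}
\subsubsection{Categories}
Unless we say otherwise, categories are stable presentable $\infty$-categories and functors preserve colimits. We write $\Map$ for the mapping spectrum and $\Ext^n=\pi_{-n}\Map$. The Drinfeld center $Z(\Hh)$ is the category of $\Hh$-bimodule endofunctors of $\Hh$, linear over the coefficient ring.

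\subsubsection{Sheaves}
Complex varieties carry the classical topology. For a locally compact space $Y$ we write $\Sh(Y,A)$ for the category of all sheaves of $A$-modules. These categories have the six operations and satisfy the K\"unneth formula \cite{Vo}.

\subsubsection{Groups}
We write $W$ for the Weyl group, $\ell$ for its length function and $X=X^*(T)=\pi_1(\check T)$. By \cite{Bo}, if $t$ is invertible in $\Lambda\subset\Q$, then $H^*(B\check G,\Lambda)$ is a polynomial ring on even generators and equals $H^*(B\check T,\Lambda)^W$.

\section{Hecke categories over ring spectra}
We define the two Hecke categories and record the finiteness properties needed for deformation theory.

\subsection{Admissible categories}
\begin{definition}
Let $A$ be a connective $\mathbb E_\infty$-ring and $\Hh$ an $A$-linear monoidal category with a compact generator $c$. An object $x$ is \emph{almost connective} if $\pi_i\Map(c,x)=0$ for $i\ll0$. This does not depend on $c$. We call $\Hh$ \emph{admissible} if $c$ can be chosen with connective endomorphism ring, the unit is compact, and almost connective objects are closed under tensor product.
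\end{definition}

Admissibility is preserved by tensor products of categories and by base change to connective $A$-algebras. In an admissible category, compact objects are almost connective. Moreover Nakayama's lemma holds: an almost connective $x$ with $x\otimes_A\pi_0A=0$ is zero, as one sees from the lowest homotopy group of $\Map(c,x)$.

\subsection{$K$-motives}
Let $\DK$ denote genuine equivariant $K$-motives over $\C$ \emph{before} reduction, that is, modules over $\mathrm{KGL}$ in the category of Hoyois \cite{Ho}, see \cite[\S2.1]{EE2}. These categories are linear over $K(\C)$. For the inclusion $i_w$ of a Bruhat stratum in $B\bs G/B$ put $\Delta_w=i_{w,!}\un$ and $\nabla_w=i_{w,*}\un$.

\begin{definition}
Let $\Hh^K_G\subset\DK(B\bs G/B)$ be generated by the $\Delta_w$ under colimits and shifts. For an $\mathbb E_\infty$-algebra $A$ over $K(\C)$ put $\Hh^K_G(A)=\Hh^K_G\otimes_{K(\C)}A$.
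\end{definition}

We use the standard maps $K(\C)\to\ku\to\Z$. The endomorphism ring of the unit in $\Hh^K_G(\KU)$ is the $T$-equivariant topological $K$-theory of a point.

\begin{lemma}\label{lem:admK}
Under convolution, $\Hh^K_G$ is an admissible monoidal category. The compact objects of $\Hh^K_G(\Z)$ form the Hecke category $\Hh_{B,B}$ of \cite{EE1,EE2}.
\end{lemma}
\begin{proof}
The arguments of \cite[\S5.4]{EE2} for $P=Q=B$ use only the six operations and Bott periodicity, so they apply before reduction. They show that the thick subcategory generated by the $\Delta_w$ is closed under convolution. They also show that it is generated by the $\nabla_w$, and by the Bott--Samelson objects of one reduced word for each $w$. These objects are compact. The mapping spectrum between two Bott--Samelson objects is the equivariant $G$-theory spectrum of the fiber product of the two resolutions \cite[\S2]{EE2}, and so is connective. This gives admissibility. The last assertion holds because reduced $K$-motives are defined by base change along $K(\C)\to\Z$, and mapping spectra of compact objects commute with base change.
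\end{proof}

\subsection{Monodromic sheaves}\label{sec:mon}
Let $\Aa=\Sh(\check G,A)$, with the convolution $F*F'=m_!(F\boxtimes F')$ and unit $\delta$. Let $\widetilde B$ be the universal cover of $\check B$ and let $e\in\Aa$ be the $!$-pushforward of its dualizing sheaf. Since $\widetilde B$ is a contractible Lie group, the map $\delta\to e$ makes $e$ an idempotent algebra. Convolution with $e$ on the right is left adjoint to the inclusion of the sheaves that are locally constant along the cosets $g\check B$, and similarly on the left.

\begin{definition}
Put $\Hh^\mon_{\check G}(A)=e\Aa e$. This is the category of sheaves that are locally constant on Bruhat cells, and it is monoidal with unit $e$. Its standard objects are $\Delta_w=e*\delta_{\dot w}*e[-\ell(w)]$. The costandard objects $\nabla_w$ are the $*$-extensions of the same local systems.
\end{definition}

The definition commutes with base change in $A$. The unit generates the category of local systems on $\check B$, and $\End(e)=A[X]$ as an $\mathbb E_2$-algebra.

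\begin{lemma}\label{lem:admmon}
If $A$ is connective, then $\Hh^\mon_{\check G}(A)$ is admissible.
\end{lemma}
\begin{proof}
The category consists of the functors from the exit path category of the Bruhat stratification to $\Mod_A$ \cite[Theorem A.9.3]{HA}. Hence the stalks at the points $\dot w$ are corepresented by compact generators with connective mapping spectra. Almost connective objects are those whose stalks are bounded below. They are closed under convolution, because $m_!$ has finite cohomological dimension. Finally $\Map(e,-)$ is the costalk at $1$. This is a finite limit of stalks, so $e$ is compact.
\end{proof}

Up to the normalization of the shift, the compact objects for $A=\Z$ form the monodromic Hecke category of \cite{EE1}. We use the following main result of that article.

\begin{theorem}[Eberhardt--Eteve \cite{EE1}]\label{thm:EE}
There is a $\Z$-linear monoidal equivalence $\Hh^K_G(\Z)\simeq\Hh^\mon_{\check G}(\Z)$. It preserves the objects $\Delta_w$ and $\nabla_w$, takes pure objects to tilting objects, and is the identity on $\End(\un)=\Z[X]$. The objects $\Delta_w$ are invertible. In particular, every compact object is dualizable.
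\end{theorem}

\section{The center of the monodromic Hecke category}
Only the monodromic side occurs in this section, so we write $G\supset B=TU$ in place of the dual groups. We fix a subring $\Lambda\subset\Q$ and put $\Aa=\Sh(G,\Lambda)$ and $\Hh=e\Aa e$. Let $\ft_\R=X_*(T)\otimes\R$, with closed dominant chamber $C$. Each $\nu\in C$ defines a standard parabolic subgroup $P_\nu$ with Levi factor $L_\nu$.

\begin{theorem}\label{thm:center}
There is a convergent spectral sequence
\[H^p\Big(BG,\ \bigoplus_{\lambda\in X_*(T)\cap C}H^q(G/P_\lambda,\Lambda)\Big)\Longrightarrow\Ext^{p+q}_{Z(\Hh)}(\un,\un).\]
In particular, if the torsion primes of $G$ are invertible in $\Lambda$, then $\Ext^n_{Z(\Hh)}(\un,\un)=0$ for odd $n$.
\end{theorem}

\subsection{Nilpotent sheaves}
We identify $\mathfrak g$ with its dual by an invariant form, and write $\mu:T^*G\to\mathfrak g$ for the moment map of left translation. Call $F\in\Aa$ \emph{nilpotent} if it is bounded and $\mu$ takes nilpotent values on its singular support $\Ss(F)$. Call $F$ \emph{central} if it is equivariant for conjugation. A central sheaf commutes with every object of $\Aa$ under convolution.

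Let $G_c$ be a maximal compact subgroup, so that $G=G_cB_+$ with $B_+=\exp(\ft_\R)U$ contractible. For $y\in\Aa$, let $\Av(y)$ be the pushforward of $\Lambda\boxtimes y$ along the conjugation map $G_c\times G\to G$. The same construction makes sense in every $\Aa$-bimodule category and commutes with bimodule functors. If $x$ is conjugation equivariant, adjunction gives a natural isomorphism
\begin{equation}\label{eq:av}
\Map(x,\Av y)\simeq C^*(G_c,\Lambda)\otimes\Map(x,y).
\end{equation}

Let $y\in\Hh$ be bounded. It is locally constant along left $B$-orbits, so it is nilpotent. It is also equivariant for conjugation by $B_+$, and $\Av(y)$ is its pushforward along the proper map $G\times^{B_+}G\to G$. Hence $\Av(y)$ is central and nilpotent.

\begin{lemma}\label{lem:MV}
Let $P=LU_P$ be a parabolic subgroup and $q:G\to G/U_P$ the projection. If $F$ is nilpotent, then $q_!F$ and $q_*F$ are locally constant along the right orbits of $Z(L)^\circ$.
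\end{lemma}
\begin{proof}
Factor $q$ into principal $\mathbb G_a$-bundles $r:G/N\to G/N'$. We claim that $r_!$ and $r_*$ preserve the condition that the moment map of the left $G$-action is nilpotent on the singular support.

Locally $r$ is a projection $V\times\C\to V$. By \cite[Theorem 1.16]{GS}, every point $(v,\xi)$ in the singular support of $r_!F'$ or $r_*F'$ is a limit of points $(v_n,\xi_n)$ such that $(v_n,z_n;\xi_n,\zeta_n)\in\Ss(F')$ and $\zeta_n\to0$. The $G$-action commutes with translation in $z$. So $\mu(v,z;\xi,\zeta)=\mu(v,\xi)+\zeta\varphi(v)$ with $\varphi$ independent of $z$. Thus $\mu(v,\xi)$ is a limit of nilpotent elements, which proves the claim.

Now $T^*(G/U_P)=G\times^{U_P}\mathfrak p$, and a nilpotent element of $\mathfrak p$ is orthogonal to the center of $\mathfrak l$. We conclude by \cite[Proposition 5.4.5]{KS}.
\end{proof}

For a standard Levi subgroup $L$, the \emph{argument} of $l\in L$ is the class of $\nu$ in $(\ft_\R/X_*(T))/W_L$, where the elliptic part of $l$ is $L$-conjugate to $\exp(2\pi i\nu)$. It depends continuously on $l$. For a $W_L$-stable open set $D\subset\ft_\R$, let $L_D$ be the open set of elements with argument in the image of $D$, and put $P_D=L_DU_P$.

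\begin{lemma}\label{lem:stalk}
Let $D$ be a small ball around $0$. If $F$ is central and nilpotent, then $\RG(G_D,F)\to F_1$ is an isomorphism.
\end{lemma}
\begin{proof}
The exponential map identifies $G_D$ with a star-shaped open subset of $\mathfrak g$, equivariantly for conjugation. Let $x=\exp Y\in G_D$ and let $\xi\in\mathfrak g$ correspond to a covector in $\Ss(F)$ at $x$. Equivariance shows that $x$ centralizes $\xi$, so $[Y,\xi]=0$. As $\xi$ is nilpotent, $\langle Y,\xi\rangle=0$. Thus $\Ss(F)$ annihilates the radial vector field, and $F$ is locally constant along rays. The claim follows from the contraction lemma \cite[\S3.7]{KS}.
\end{proof}

\subsection{The space of logarithms}
\begin{construction}
Let $\mathfrak B$ be the quotient of $G/B\times C$ which collapses $G/B\times\{\nu\}$ to $G/P_\nu$. Let $\Log\subset G\times\mathfrak B$ be the set of triples $(x,gP_\nu,\nu)$ such that $g^{-1}xg$ lies in $P_\nu$ and its image in $L_\nu$ has argument $\nu$. This set is closed, since it is the image of the closed set
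\[\{(x,gB,\nu): g^{-1}xg\in\exp(2\pi i\nu)B_+\}.\]
The two projections $p:\Log\to G$ and $\rho:\Log\to C$ therefore define a proper map to $G\times C$. Put $\Ll=p_!\Lambda$.
\end{construction}

\begin{lemma}\label{lem:charts}
Let $\nu_0\in C$ and $P=P_{\nu_0}$, and let $D$ be a small ball around $\nu_0$. Then $(x,gP_\nu,\nu)\mapsto(x,gP)$ is a homeomorphism
\[\rho^{-1}(D\cap C)\xrightarrow{\ \sim\ }G\times^PP_D.\]
The sheaf $\Ll$ is central and nilpotent, and
\[H^*(\Ll_1)=\bigoplus_{\lambda\in X_*(T)\cap C}H^*(G/P_\lambda,\Lambda).\]
\end{lemma}
\begin{proof}
Put $L=L_{\nu_0}$. The ball $D$ meets only the walls through $\nu_0$, so $D\cap C=D/W_L$. For $l\in L_D$, the elliptic part of $l$ equals $\exp(2\pi i\nu')$ for a unique $\nu'$ that is $L$-conjugate to an element $\nu\in D\cap C$. The parabolic subgroup of $L$ defined by $\nu'$ contains $l$, and the image of $l$ in its Levi quotient has argument $\nu$. By the uniqueness of $\nu'$, it is the only parabolic subgroup of type $\nu$ with these properties. So our map is a continuous bijection. Both sides are proper over $G\times(D\cap C)$, hence it is a homeomorphism.

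Fix a point of $(\ft_\R/X_*(T))/W$. The roots take values in finitely many cosets of $\Z$ on its lifts $\nu_0\in C$, so one radius works for all these lifts. Over the corresponding open subset of $G$, the space $\Log$ is the disjoint union of the charts $G\times^PP_D$, and each chart is proper over this subset. The covectors annihilated by the differential of $G\times^PP\to G$ at $(x,gP)$ lie in $\mathrm{Ad}(g)\mathfrak u_P$. Hence $\Ll$ is nilpotent by \cite[Proposition 5.4.4]{KS}. It is central because $p$ is equivariant. Finally $p^{-1}(1)=\bigsqcup_\lambda G/P_\lambda$.
\end{proof}

The chart at $\nu_0=0$ is an open embedding $G_D\subset\Log$. It gives a natural transformation
\[\eta_F:\Map(\Ll,F)\longrightarrow\RG(G_D,F)\longrightarrow F_1.\]

\begin{proposition}\label{prop:corep}
The map $\eta_F$ is an isomorphism if $F$ is central and nilpotent, and also if $F$ is a bounded object of $\Hh$.
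\end{proposition}
\begin{proof}
Let $F$ be central and nilpotent. We have $\Map(\Ll,F)=\RG(C,\mathcal G)$ with $\mathcal G=\rho_*p^!F$. We claim that $\mathcal G$ is locally constant on each open ray in $C$.

Let $\nu_0\neq0$ and use the chart of Lemma \ref{lem:charts}. Let $F_L$ be the $!$-restriction of $q_*F$ to $L=P/U_P\subset G/U_P$. By Lemma \ref{lem:MV}, $F_L$ is equivariant for the action of $\R$ by multiplication with the central elements $\exp(2\pi is\nu_0)$. Its $*$-pushforward $\mathcal G'$ along the argument map is therefore equivariant for translation by $\R\nu_0$.

Now push $p^!F$ forward along $G\times^PP_D\to G/P\times(D\cap C)$. The result is $G$-equivariant. By base change, its restriction to the fiber over the base point of $G/P$ is a shift of $\mathcal G'$. So, locally on $G/P$, it is the pullback of a shift of $\mathcal G'$. Pushing forward along the compact space $G/P$ shows that $\mathcal G$ is locally constant on the ray through $\nu_0$. This proves the claim.

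By the contraction lemma, $\RG(C,\mathcal G)$ is the stalk $\mathcal G_0$. This stalk is the colimit of $\RG(G_D,F)$ over small balls $D$, which is $F_1$ by Lemma \ref{lem:stalk}.

If $y\in\Hh$ is bounded, the first case applies to $\Av(y)$. The transformation $\eta$ is compatible with conjugation, so \eqref{eq:av} identifies $\eta_{\Av(y)}$ with $C^*(G_c,\Lambda)\otimes\eta_y$. Since $\Lambda$ is a direct summand of $C^*(G_c,\Lambda)$, the map $\eta_y$ is an isomorphism.
\end{proof}

\begin{corollary}\label{cor:invertible}
The object $e*\Ll\simeq e*\Ll*e$ of $\Hh$ is invertible.
\end{corollary}
\begin{proof}
By Proposition \ref{prop:corep}, it corepresents $y\mapsto y_1$ on bounded objects of $\Hh$. We find a second corepresenting object. Up to shift, $\omega_{U^-}*e$ is the $!$-pushforward of the constant sheaf along the local homeomorphism $U^-\times\widetilde B\to G$. So for $y\in\Hh$ we have, up to shift,
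\[\Map(e*\omega_{U^-}*e,y)\simeq\RG(U^-\times\widetilde B,y)\simeq\RG(U^-,y)\simeq y_1.\]
The last step is the contraction lemma for conjugation by a regular cocharacter. Now $\omega_{U^-}=\delta_{\dot w_0}*\omega_U*\delta_{\dot w_0^{-1}}$, and $\omega_U*\delta_{\dot w_0^{-1}}*e$ already lies in $\Hh$. Hence $e*\omega_{U^-}*e$ is a shift of $\Delta_{w_0}*\Delta_{w_0}$, which is invertible.
\end{proof}

\subsection{Descent along the Springer resolution}
\begin{lemma}\label{lem:descent}
Every central nilpotent sheaf $F$ lies in the thick subcategory of $\Aa$ generated by the objects $\Av(y)$ with $y\in\Hh$.
\end{lemma}
\begin{proof}
Let $\pi:G\times^BU\to G$ be the Springer map and $\Spr=\pi_*\Lambda[2\dim U]$. The fundamental class of $\pi^{-1}(1)$ gives an equivariant map $\delta\to\Spr$. Let $I$ be its fiber. Over each residue field of $\Lambda$, the sheaf $\Spr$ is perverse because $\pi$ is semismall, and the map is injective because $\delta$ is simple. So $I[1]$ is perverse over each residue field.

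Multiplication $G^n\to G$ is affine. By Artin's vanishing theorem, $I^{*n}[n]$ lies in perverse degrees $\geq0$ over each residue field. The stalk of $I^{*n}$ at $1$ is therefore a perfect complex with Tor-amplitude in degrees $\geq n-\dim G$. For $n>\dim G$ it follows that the natural map $I^{*n}\to\delta$ is zero in $\Aa$. Its cone is an iterated extension of the objects $I^{*i}*\Spr$ with $i<n$, and $\delta$ is a direct summand of this cone.

Next, $\Av(\Lambda_U)$ is obtained by applying $\pi_*$ to the pushforward of the constant sheaf along the compact torus bundle $G_c\times U\to G\times^BU$. That pushforward is, up to shift, the Koszul complex on the Chern classes of the bundle. These classes are nilpotent, so $\Spr$ lies in the thick subcategory generated by $\Av(\Lambda_U)$.

Since $F$ and $I$ are central, $F=F*\delta$ thus lies in the thick subcategory generated by the objects
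\[F*I^{*i}*\Av(\Lambda_U)\simeq\Av(y_i),\qquad y_i=I^{*i}*F*\Lambda_U.\]
By Lemma \ref{lem:MV}, $F*\Lambda_U$ is locally constant along the cosets $gB$, and hence so is $y_i$. As $y_i$ is also equivariant for conjugation by $B$, it lies in $\Hh$.
\end{proof}

\subsection{Endomorphisms of the unit}
\begin{proof}[Proof of Theorem \ref{thm:center}]
Consider the $(\Aa,\Hh)$-bimodule $\Mm=\Aa e$. Let $\Ee$ be the category of its $\Hh$-linear endofunctors, $a:\Aa\to\Ee$ the action functor and $E=\End_\Ee(\un)$.

The $\Aa$-linear endofunctors of $\Mm$ form the category $e\Aa e=\Hh$. So $Z(\Hh)$ is the category of $(\Aa,\Hh)$-linear endofunctors of $\Mm$. This is also the center of the $\Aa$-bimodule $\Ee$. By the K\"unneth formula, that center is the totalization of the categories $\Sh(G^n,\Ee)$, which is the category of conjugation equivariant objects of $\Ee$. Taking endomorphisms of the unit gives
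\[\End_{Z(\Hh)}(\un)\simeq\mathrm{Tot}\,C^*(G^\bullet,E)=E^{hG}.\]
It suffices to prove that $E\simeq\Ll_1$. Indeed, by Lemma \ref{lem:charts} the required spectral sequence is then the homotopy fixed point spectral sequence. It converges because $E$ is bounded, and its coefficients are constant because $G$ is connected.

We claim that for central $x$ and central nilpotent $F$, the map
\begin{equation}\label{eq:ff}
\Map_\Aa(x,F)\longrightarrow\Map_\Ee(a(x),a(F))
\end{equation}
is an isomorphism. First replace $F$ by $y\in\Hh$. Since $e$ and $a(e)$ are idempotent algebras, we may replace $x$ by $e*x*e$ on both sides. But $a(e)\Ee a(e)$ is the category of $\Hh$-linear endofunctors of $e\Mm=\Hh$, so $a$ restricts to an equivalence $e\Aa e\simeq a(e)\Ee a(e)$. Thus \eqref{eq:ff} is an isomorphism for $y$. By \eqref{eq:av} it is one for $\Av(y)$, and by Lemma \ref{lem:descent} it is one for $F$.

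As $\Ll$ is central, the endofunctor $a(\Ll)$ of $\Mm$ is isomorphic to right convolution with $e*\Ll$. It is therefore invertible by Corollary \ref{cor:invertible}. Using \eqref{eq:ff} and Proposition \ref{prop:corep}, we obtain
\[E\simeq\End_\Ee(a(\Ll))\simeq\End_\Aa(\Ll)\simeq\Ll_1.\qedhere\]
\end{proof}

\section{Rigidity of monoidal categories}
In this section $A$ is a connective $\mathbb E_\infty$-ring such that $\pi_0A=\Lambda$, the odd homotopy groups vanish, and the even ones are finite free $\Lambda$-modules.

\begin{theorem}\label{thm:rigid}
Let $\Hh_1,\Hh_2$ be admissible $A$-linear monoidal categories with monoidal equivalences $\Hh_1\otimes_A\Lambda\simeq\Hh\simeq\Hh_2\otimes_A\Lambda$. Assume that the compact objects of $\Hh$ are dualizable, that $\End_\Hh(\un)$ is discrete, and that $\Ext^n_{Z(\Hh)}(\un,\un)=0$ for all odd $n\geq5$. Then the given equivalence over $\Lambda$ lifts to an $A$-linear monoidal equivalence $\Hh_1\simeq\Hh_2$.
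\end{theorem}

\begin{proof}
We write $\Hh$ as a category of modules over an algebra and lift that algebra.

\emph{Step 1.} The category $\Hh^e=\Hh\otimes_\Lambda\Hh^{\mathrm{rev}}$ acts on $\Hh$. The module functor $\Hh^e\to\Hh$, $x\boxtimes y\mapsto x*y$, preserves compact objects and its image generates. Since compact objects are dualizable, its right adjoint is $\Hh^e$-linear. By the Barr--Beck--Lurie theorem, $\Hh$ is the category of right modules over an algebra $\fa\in\Hh^e$, with
\[\Map(x\boxtimes y,\fa)=\Map_\Hh(x*y,\un).\]
In particular $\fa$ is almost connective. Moreover $Z(\Hh)$ is the category of $\fa$-bimodules.

Let $\Omega$ be the fiber of the multiplication $\fa\otimes\fa\to\fa$. We have an exact sequence of $\Ext$-groups of bimodules
\[\Ext^n_\Hh(\un,\un)=\Ext^n(\fa\otimes\fa,\fa)\to\Ext^n(\Omega,\fa)\to\Ext^{n+1}(\fa,\fa)=\Ext^{n+1}_{Z(\Hh)}(\un,\un).\]
Hence
\begin{equation}\label{eq:vanish}
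\Ext^{2j+2}(\Omega,\fa)=0\qquad\text{for }j\geq1.
\end{equation}

\emph{Step 2.} Put $\Cc=\Hh_1\otimes_A\Hh_2^{\mathrm{rev}}$. For a connective $A$-algebra $A'$, let $\Cc(A')$ be the monoidal category of almost connective objects in $\Cc\otimes_AA'$. As $\Cc$ is a category of modules over a connective ring, $\Cc(-)$ preserves pullbacks along maps that are surjective on $\pi_0$. Also $\Cc(A)=\lim_j\Cc(A_j)$ for $A_j=\tau_{\leq2j}A$. For both facts see \cite[\S16.2, \S19.2]{SAG}. The same then holds for the spaces of algebras in these categories.

Suppose that $\fa$ has been lifted to an algebra $\fa_{j-1}\in\Cc(A_{j-1})$. Put $N=\pi_{2j}A[2j+1]$. By \cite[\S7.4.1]{HA}, we have
\[A_j=A_{j-1}\times_{\Lambda\oplus N}\Lambda.\]
So $\fa_{j-1}$ lifts to $A_j$ provided that its base change to $\Lambda\oplus N$ is the trivial deformation of $\fa$.

We show that every deformation of $\fa$ over $\Lambda\oplus N$ is trivial. Since $\Lambda\oplus N=\Lambda\times_{\Lambda\oplus N[1]}\Lambda$, such a deformation is given by an automorphism of the trivial deformation over $\Lambda\oplus N[1]$ that reduces to the identity. Such an automorphism is a derivation $\fa\to\fa\otimes N[1]$, that is, a bimodule map $\Omega\to\fa\otimes N[1]$ \cite[Theorem 7.3.5.1]{HA}. All these maps are null by \eqref{eq:vanish}. Passing to the limit over $j$, we obtain an almost connective algebra $\tilde\fa\in\Cc$ that lifts $\fa$.

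\emph{Step 3.} The category $\mathcal N$ of right $\tilde\fa$-modules in $\Cc$ is an $(\Hh_1,\Hh_2)$-bimodule, and its base change to $\Lambda$ is $\Hh$. Acting on the free module $\tilde\fa$ gives functors $f_i:\Hh_i\to\mathcal N$, which become equivalences over $\Lambda$. They preserve compact objects, so their right adjoints are continuous and commute with base change. Both $f_i$ and its right adjoint preserve almost connective objects. By Nakayama's lemma, the unit and the counit are isomorphisms on such objects. These objects generate, so $f_1$ and $f_2$ are equivalences.

The right action of $\Hh_2$ on the free left $\Hh_1$-module $\mathcal N$ now defines a monoidal functor $\Hh_2\to\Hh_1$. Its underlying functor is the equivalence $f_1^{-1}f_2$, and it reduces to the given one.
\end{proof}

\section{Koszul duality}
We return to the notation of the introduction and put $\Lambda=\Z[1/t]$ and $A=\ku[1/t]$.

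\subsection{Equivalence of Hecke categories}
\begin{theorem}\label{thm:main}
There is an $A$-linear monoidal equivalence
\[\Phi:\Hh^K_G(A)\xrightarrow{\ \sim\ }\Hh^\mon_{\check G}(A)\]
lifting the equivalence of Theorem \ref{thm:EE}. It satisfies $\Phi(\Delta_w)\simeq\Delta_w$ and $\Phi(\nabla_w)\simeq\nabla_w$.
\end{theorem}
\begin{proof}
Both categories are admissible by Lemmas \ref{lem:admK} and \ref{lem:admmon}, and Theorem \ref{thm:EE} identifies their base changes to $\Lambda$. The hypotheses of Theorem \ref{thm:rigid} hold by Theorem \ref{thm:EE} and by Theorem \ref{thm:center} applied to $\check G$. This gives $\Phi$.

The spectrum $\Map(\Phi\Delta_w,\Delta_w)$ is bounded below, and its base change to $\Lambda$ is the discrete ring $\End(\Delta_w)\simeq\Lambda[X]$. So it is connective and the identity lifts. The lift is an isomorphism by Nakayama's lemma. The same argument applies to $\nabla_w$.
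\end{proof}

\subsection{Forgetting equivariance}
On either side, let $\Tt=\Mod_S$ be the monoidal subcategory generated by the unit, where $S=\End(\un)$. The $\mathbb E_2$-algebra $S$ has an augmentation $S\to A$. For $K$-motives it is pullback along $\pt\to\pt/B$. For monodromic sheaves it is the augmentation of the group ring $A[X]$.

\begin{lemma}\label{lem:augmentation}
One can choose $\Phi$ to be compatible with the augmentations.
\end{lemma}
\begin{proof}
Transport the $K$-theoretic augmentation by $\Phi$ to an $\mathbb E_2$-map $A[X]\to A$. This is the same as a pointed map $B\check T=B^2X\to B^2\GL_1(A)$, and it is trivial on $\pi_2$. It therefore defines a class $\tau\in[B\check T,Y]$, where $Y$ is the $3$-connected cover of $B^2\GL_1(A)$. We must arrange that $\tau=0$.

The class $\tau$ is $W$-invariant. Indeed, the subcategory generated by $\Delta_w$ is an invertible $\Tt$-bimodule. It defines an $\mathbb E_2$-automorphism $\sigma_w$ of $S$, and $\Phi$ intertwines these automorphisms. For $K$-motives the bimodule consists of the Tate objects on $B\bs BwB/B$. So $\sigma_w$ is induced by the action of $w$ on $\pt/T$, which fixes the base point and hence preserves the augmentation. For monodromic sheaves the bimodule consists of the local systems on $\dot w\check T$, so $\sigma_w$ is induced by the action of $w$ on $\check T$.

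The infinite loop space $Y$ has homotopy groups $\pi_{2j+2}Y=\pi_{2j}A$ for $j\geq1$, and no others. Since all cohomology involved is even, $[B\check T,Y]$ and $[B\check G,Y]$ are complete filtered groups with graded pieces $H^{2j+2}(-,\pi_{2j}A)$. The leading term of an invariant class on $B\check T$ is invariant, so it comes from $B\check G$. By successive approximation, $\tau$ extends to a class $\tilde\tau\in[B\check G,Y]$.

Looping $\tilde\tau$ gives a multiplicative local system of invertible $A$-modules on $\check G$, whose base change to $\Lambda$ is trivial. Tensoring with it is a monoidal automorphism of $\Hh^\mon_{\check G}(A)$. On $\Tt$, this automorphism changes the class of an augmentation by $\pm\tau$. We compose $\Phi$ with it or with its inverse.
\end{proof}

Put $A'=\KU[1/t]$, and let $i_w$ denote the inclusion of a Schubert cell. Call a sheaf of $A'$-modules \emph{tilting} if its $*$- and $!$-restrictions to each cell $w$ are finite sums of copies of $A'[\ell(w)]$.

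\begin{theorem}\label{thm:selfdual}
There is an $A'$-linear equivalence
\[\Sh_{(B)}(G/B,A')\simeq\Sh_{(\check B)}(\check B\bs\check G,A')\]
taking $i_{w,!}A'$ to $i_{w,!}A'[\ell(w)]$ and $i_{w,*}A'$ to $i_{w,*}A'[\ell(w)]$. It takes the pushforward of the constant sheaf from a Bott--Samelson variety to a tilting sheaf.
\end{theorem}
\begin{proof}
Choose $\Phi$ as in Lemma \ref{lem:augmentation}, and apply $\Mod_{A'}\otimes_\Tt-$ to both sides. On the monodromic side this takes coinvariants for left translation by $\check B$. By descent along $\check G\to\check B\bs\check G$, the result is $\Sh_{(\check B)}(\check B\bs\check G,A')$. The image of $\Delta_w$ is $i_{w,!}A'[\ell(w)]$.

On the other side, forget the left equivariance and apply Betti realization \cite{Ay}. Realization takes $\mathrm{KGL}$ to $\KU$. It commutes with $i_{w,!}$ and $i_{w,*}$ on Tate spheres, hence on $\mathrm{KGL}$, which is a colimit of them. We obtain a functor
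\[\Mod_{A'}\otimes_\Tt\Hh^K_G(A)\longrightarrow\Sh_{(B)}(G/B,A')\]
which preserves standard and costandard objects. Each of these two families generates both categories. In both, $\Map(\Delta_x,\nabla_y)$ vanishes for $x\neq y$, and for $x=y$ it is free of rank one over $A'$ on the canonical map. So the functor is an equivalence.

Costandard objects are determined by this orthogonality, so they correspond as stated. Finally, the fibers of a Bott--Samelson map are paved by affine spaces. By Bott periodicity, the $*$- and $!$-restrictions of the pushforward are finite sums of copies of $A'$. Its image is therefore tilting.
\end{proof}

For $x\leq y$ in $W$ consider the open Richardson varieties
\[R_{x,y}=(ByB\cap B^-xB)/B,\qquad\check R_{x,y}=\check B\bs(\check By\check B\cap\check Bx\check B^-).\]
They are smooth of dimension $d=\ell(y)-\ell(x)$.

\begin{corollary}\label{cor:richardson}
There are isomorphisms $\KU^i(R_{x,y})[1/t]\simeq\KU^{i+d}(\check R_{x,y})[1/t]$.
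\end{corollary}
\begin{proof}
The opposite cell $B^-xB/B$ is a transversal slice to the cell $x$, and a cocharacter contracts it to a point. The contraction lemma gives
\[\Map(i_{x,!}A',i_{y,!}A')\simeq\RG_c(R_{x,y},A'),\]
and likewise for $\check G$. Theorem \ref{thm:selfdual} then yields $\RG_c(R_{x,y},A')\simeq\RG_c(\check R_{x,y},A')[d]$. Now apply Poincar\'e duality.
\end{proof}

\subsection{Failure for ordinary cohomology}
Let $G=\mathrm{Sp}_6$. Write $\mathcal P_w$ for the indecomposable parity sheaves with coefficients in $\F_2$ on $G/B$ \cite{JMW}, and $\mathsf T_w$ for the indecomposable tilting perverse $\F_2$-sheaves on $\check B\bs\check G$.

\begin{theorem}\label{thm:failure}
There is $w\in W$ such that the stalk of $\mathcal P_w$ at the base point has total dimension $3$, while $(\mathsf T_w:\Delta_1)\leq2$. There is no equivalence as in Theorem \ref{thm:selfdual} with $A'$ replaced by $\F_2[u^{\pm1}]$, where $u$ has degree $2$.
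\end{theorem}
\begin{proof}
Let $G/P$ be the Lagrangian Grassmannian with base point $V_0$. Let $Z$ be the Schubert variety of Lagrangians $V$ with $\dim(V\cap V_0)\geq2$. It has a resolution
\[f:\widetilde Z=\{(H,V):H\subset V\cap V_0,\ \dim H=2\}\longrightarrow Z,\]
which is an isomorphism away from $V_0$. The fiber over $V_0$ is $\mathbb P^2$. Its normal bundle is $(V_0/H)^{\otimes-2}=\mathcal O(-2)$. Let $w$ index the preimage of $Z$ in $G/B$.

Skyscraper summands of $f_*\F_2$ are detected by the intersection form of the fiber \cite[\S3]{JMW}. This form is multiplication by $c_1(\mathcal O(-2))$ followed by the Poincar\'e pairing, so it vanishes modulo $2$. Hence $f_*\F_2$ is an indecomposable parity sheaf. Its pullback to $G/B$ is again indecomposable \cite[\S3]{Wi}, so it is a shift of $\mathcal P_w$. The stalk at the base point is $H^*(\mathbb P^2,\F_2)$, of dimension $3$.

Now work in the parabolic $K$-motivic Hecke category $\Hh_{B,P}$ of \cite{EE2}, and let $i$ be the inclusion of $V_0$. The structure sheaf of the fiber defines maps $i_*\un\to f_*\un\to i_*\un$. Composition is convolution in $G$-theory, so the composite is multiplication by the equivariant Euler characteristic of the Koszul class of the normal bundle. The image of this element under the augmentation $\Z[X]\to\Z$ is
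\[\chi(\mathbb P^2,\mathcal O)-\chi(\mathbb P^2,\mathcal O(2))=1-6=-5,\]
which is odd.

The pullbacks of $i_*\un$ and $f_*\un$ to $B\bs G/B$ are parabolic Bott--Samelson objects in the sense of \cite[\S5.4]{EE2}. They are thus pure, and their stalks at the base point have ranks $1$ and $3$. Apply Theorem \ref{thm:EE} and specialize the left action of $\Z[X]$ along $\Z[X]\to\F_2$. We obtain tilting perverse sheaves $\mathsf T'$ and $\mathsf T''$ in which $\Delta_1$ has multiplicities $1$ and $3$. By the computation above, $\mathsf T'$ is a direct summand of $\mathsf T''$. The complement is supported on the closure of the cell $w$ and is nonzero on that cell, so it contains $\mathsf T_w$ as a summand. Hence $(\mathsf T_w:\Delta_1)\leq2$.

Finally, suppose that an equivalence over $\F_2[u^{\pm1}]$ exists. It takes the periodization of $f_*\F_2$, pulled back to $G/B$, to a tilting object with local endomorphism ring. The periodization of $\mathsf T_w$ is another such object. Both have the same support and rank one on the open cell. For parity reasons, maps between them on that cell extend, so they are isomorphic, exactly as in \cite[Theorem 2.12]{JMW}. This contradicts the first assertion.
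\end{proof}

\begin{thebibliography}{AMRW}
\bibitem[AMRW]{AMRW} P. Achar, S. Makisumi, S. Riche, G. Williamson, \emph{Koszul duality for Kac--Moody groups and characters of tilting modules}, J. Amer. Math. Soc. 32 (2019).
\bibitem[AR]{AR} P. Achar, S. Riche, \emph{Modular perverse sheaves on flag varieties I: tilting and parity sheaves}, Ann. Sci. \'Ec. Norm. Sup\'er. 49 (2016).
\bibitem[Ay]{Ay} J. Ayoub, \emph{Note sur les op\'erations de Grothendieck et la r\'ealisation de Betti}, J. Inst. Math. Jussieu 9 (2010).
\bibitem[BGS]{BGS} A. Beilinson, V. Ginzburg, W. Soergel, \emph{Koszul duality patterns in representation theory}, J. Amer. Math. Soc. 9 (1996).
\bibitem[BN1]{BN} D. Ben-Zvi, D. Nadler, \emph{The character theory of a complex group}, preprint (2009).
\bibitem[BN2]{BN2} D. Ben-Zvi, D. Nadler, \emph{Potent categorical representations}, preprint (2025).
\bibitem[BFO]{BFO} R. Bezrukavnikov, M. Finkelberg, V. Ostrik, \emph{Character $D$-modules via Drinfeld center of Harish-Chandra bimodules}, Invent. Math. 188 (2012).
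\bibitem[BY]{BY} R. Bezrukavnikov, Z. Yun, \emph{On Koszul duality for Kac--Moody groups}, Represent. Theory 17 (2013).
\bibitem[Bo]{Bo} A. Borel, \emph{Sous-groupes commutatifs et torsion des groupes de Lie compacts connexes}, T\^ohoku Math. J. 13 (1961).
\bibitem[De]{De} S. Devalapurkar, \emph{Chromatic aberrations of geometric Satake over the regular locus}, preprint.
\bibitem[Eb]{Eb} J. N. Eberhardt, \emph{$K$-theory Soergel bimodules}, arXiv:2208.01665.
\bibitem[EE1]{EE1} J. N. Eberhardt, A. Eteve, \emph{Universal Koszul duality for Kac--Moody groups}, preprint.
\bibitem[EE2]{EE2} J. N. Eberhardt, A. Eteve, \emph{The parabolic $K$-motivic Hecke category}, preprint (2025).
\bibitem[GS]{GS} S. Guillermou, P. Schapira, \emph{Microlocal theory of sheaves and Tamarkin's non displaceability theorem}, in: Homological mirror symmetry and tropical geometry, Springer (2014).
\bibitem[Ho]{Ho} M. Hoyois, \emph{The six operations in equivariant motivic homotopy theory}, Adv. Math. 305 (2017).
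\bibitem[JMW]{JMW} D. Juteau, C. Mautner, G. Williamson, \emph{Parity sheaves}, J. Amer. Math. Soc. 27 (2014).
\bibitem[KS]{KS} M. Kashiwara, P. Schapira, \emph{Sheaves on manifolds}, Springer (1990).
\bibitem[LN]{LN} P. Li, D. Nadler, \emph{Uniformization of semistable bundles on elliptic curves}, Adv. Math. 380 (2021).
\bibitem[LNY]{LNY} P. Li, D. Nadler, Z. Yun, \emph{Functions on the commuting stack via Langlands duality}, Ann. of Math. 200 (2024).
\bibitem[HA]{HA} J. Lurie, \emph{Higher Algebra} (2017).
\bibitem[SAG]{SAG} J. Lurie, \emph{Spectral Algebraic Geometry} (2018).
\bibitem[Ma]{Ma} A. Mathew, \emph{The Galois group of a stable homotopy theory}, Adv. Math. 291 (2016).
\bibitem[MV]{MV} I. Mirkovi\'c, K. Vilonen, \emph{Characteristic varieties of character sheaves}, Invent. Math. 93 (1988).
\bibitem[Ta]{Ta} J. Taylor, \emph{Universal monodromic tilting sheaves}, preprint (2023).
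\bibitem[Vo]{Vo} M. Volpe, \emph{The six operations in topology}, preprint (2021).
\bibitem[Wi]{Wi} G. Williamson, \emph{Modular intersection cohomology complexes on flag varieties}, Math. Z. 272 (2012).
\end{thebibliography}

\end{document}
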